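\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathrm{err}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{The Scaling Limit of Schelling Segregation\\ with Heterogeneous Tolerances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Schelling's segregation process on a torus of dimension one, two or three. Individuals of two equally likely types carry their own tolerance thresholds, none above $1/2$. Unhappy individuals of opposite types trade places until no trade is possible. We determine the final pattern for large neighborhood radius $w$, for a class of tolerance distributions that includes the uniform law on every sufficiently short interval $[\tau_0,1/2]$. Almost everyone ends with no neighbor of the other type. The segregated regions have width of order $w\sqrt{\log w}$, and after an explicit rescaling they converge to the nodal domains of the Bargmann--Fock Gaussian field. To our knowledge this is the first scaling limit for the final state of a Schelling process in more than one dimension.
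\end{abstract}

\section{Introduction}

Schelling~\cite{Sch} observed that a city can become segregated even if every resident is content with an evenly mixed neighborhood. In his model, individuals of two types live on a line or a grid. Each has a tolerance $\tau$, and wants to move when less than a fraction $\tau$ of the neighborhood shares his or her type. In simulations, a random arrangement quickly turns into a patchwork of winding one-type regions and then stops changing.

Brandt, Immorlica, Kamath and Kleinberg~\cite{BIKK} began the rigorous study of this final state. For a ring with neighborhood radius $w$, common tolerance $1/2$, and random swaps between unhappy individuals, they bounded the average run length by $O(w^2)$. They asked for the limiting distribution of run lengths, for an analysis in which tolerances differ between individuals, and above all for an understanding of the patterns seen in two dimensions.

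We treat these three questions together. We keep the swap dynamics of~\cite{BIKK} and give each individual an independent tolerance, which he or she keeps when moving. Suppose for example that tolerances are uniform on $[\tau_0,1/2]$, where $\tau_0<1/2$ is fixed and close enough to $1/2$. In dimension $d\le3$, set
\[
\ell=w\sqrt{\frac{d\log w}{6\tau_0}} .
\]
We prove that, as first the size of the torus and then $w$ tend to infinity, the final configuration viewed at scale $\ell$ converges to the sign of the Gaussian field with covariance $e^{-|x-y|_2^2/2}$ (Theorem~\ref{thm:main}). The same field appears for every tolerance distribution in our class. Only the constant in $\ell$ changes.

Thus segregation is complete at the scale of a neighborhood, while the distance to the nearest member of the other type does not grow with the city. On a ring, run lengths are governed by the gaps between zeros of a Gaussian process. In the plane, the regions are the nodal domains of a random analytic function. The theorem needs the density of tolerances at $1/2$ to be finite and larger than an absolute constant. In particular it does not cover the case in which all tolerances equal $1/2$.

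\paragraph{Our techniques}
When tolerances are spread out, the number of unhappy individuals near a site is proportional to the local imbalance between the types. The imbalance therefore grows exponentially while it diffuses. It needs time of order $\log w$ to become macroscopic, and by then diffusion has smoothed it over a distance $w\sqrt{\log w}$. The more tolerant individuals then hold the pattern in place.

Two things keep this from being a linearization argument. First, the dynamics is not linear even at vanishing amplitude. When the imbalance at a site decreases, those who have left do not return, so the response depends on the whole past. This hysteresis is of the same order as the linear term. We control it by a deterministic inequality (Lemma~\ref{lem:hyst}), which bounds its accumulated effect by a second time derivative.

Second, the remaining errors must average out over space, so we need to know that they are local. But swaps sort individuals by tolerance. The process is not monotone, and people with nearly equal tolerances might collect in one place and amplify a distant disturbance. We bound this effect using the fact that swaps conserve the overall distribution of tolerances. Faster decay of the normalized imbalance then gives better locality, and better locality gives faster decay. In dimensions up to three this iteration reaches the exponent of the central limit theorem.

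\subsection{Related Work}

The closest result is by Holden and Sheffield~\cite{HS}, who study common tolerance $1/2$, mainly with single-site updates in place of swaps. They find a scaling limit for the early dynamics in every dimension. In dimension one they also prove that the final state converges at scale $w$, as conjectured in~\cite{BIKK}. Their limit is defined through a nonlinear equation with white noise data. Barmpalias, Elwes and Lewis-Pye treat other common tolerances on the ring~\cite{BEL1}, and a separate tolerance for each of the two types~\cite{BEL2}.

In higher dimensions the published results on the final state concern variants in which individuals change type, with tolerances other than $1/2$. They identify regimes of stasis, takeover and segregation~\cite{BEL3}, and show that regions can be exponentially large~\cite{IKLZ,OF}. They do not describe the shape of the regions. Tolerances that vary between individuals have been studied by simulation, motivated in part by survey data~\cite{XZ,HB}.

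The idea that Gaussian nodal sets appear when a system leaves a linearly unstable state comes from the theory of spinodal decomposition. It was made rigorous for particle systems by De Masi, Pellegrinotti, Presutti and Vares~\cite{DPPV} and by De Masi, Orlandi, Presutti and Triolo~\cite{DOPT}, and for the Allen--Cahn equation by Hairer, L\^e and Rosati~\cite{HLR}. In those models the nonlinearity is smooth and of higher order, and the pattern is transient. We take the notions of firewall and incubator from~\cite{BIKK}, with new definitions. Our reduction to an infinite lattice is a standard propagation of chaos argument~\cite{Sz}.

\section{Preliminaries}

Fix $d\in\{1,2,3\}$. One individual lives at each site of the torus $(\Z/n\Z)^d$. Distances are in the maximum norm $|\cdot|$ unless we say otherwise. The \emph{neighborhood} $N(x)$ consists of the $W=(2w+1)^d$ sites within distance $w$ of $x$. Write $Kg(x)$ for the average of $g$ over $N(x)$. If $\sigma(x)=\pm1$ is the type at $x$, the \emph{bias} is $b=K\sigma$.

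An individual with tolerance $\tau\in[0,1/2]$ is \emph{unhappy} if less than a fraction $\tau$ of the neighborhood has his or her type. In terms of the \emph{slack} $\theta=1-2\tau$, this says $\sigma(x)b(x)<-\theta$. Initially all types and slacks are independent, types are uniform, and slacks have distribution function $F$. At each step two individuals are drawn uniformly at random. They trade places if they are of opposite types and both unhappy.

\begin{definition}
$F$ is \emph{admissible with slope $\gamma$} if it is concave on $[0,1]$, if $F(s)=\gamma s+O(s^2)$ as $s\downarrow0$, and if $F(s_1)=1$ for some $s_1<1$.
\end{definition}

Uniform tolerances on $[\tau_0,1/2]$, with $0<\tau_0<1/2$, give an admissible $F$ of slope $1/(1-2\tau_0)$. Put $\eps=1/\gamma$ and $\lambda=1-\eps$. An admissible $F$ is $\gamma$-Lipschitz, and there is a constant $A=A(F)$ such that
\begin{equation}\label{eq:F}
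F(s)\ge\min\{1,s/s_1\},\qquad |\eps F(s)-s|\le As^2\qquad(0\le s\le1).
\end{equation}

A \emph{firewall} is a finite set $U$ of sites of one type, such that every occupant has at least the fraction he or she requires of the neighborhood inside $U$. No member of a firewall can be the first to leave it, so none ever moves.

\begin{prop}
Almost surely the process reaches a configuration $\sigma_\infty$ in which no swap is possible.
\end{prop}
\begin{proof}
Count the pairs of neighbors of equal type. Suppose an unhappy plus at $x$ swaps with an unhappy minus at $y$, so that $Wb(x)\le-1$ and $Wb(y)\ge1$. Changing the type at $x$ raises the count by $1-Wb(x)\ge2$. Changing the type at $y$ next raises it by at least $Wb(y)-1\ge0$. So there are finitely many swaps, and while a swap is possible one will eventually occur.
\end{proof}

The \emph{Bargmann--Fock field} is the smooth centered Gaussian field $G$ on $\R^d$ with $\E\,G(x)G(y)=e^{-|x-y|_2^2/2}$. The length scale of the final pattern will be
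\[
\ell=w\sqrt{\frac{d\log w}{3\lambda}} .
\]

\section{Analysis}\label{sec:analysis}

We first replace the large torus by a process on $\Z^d$. Section~\ref{sec:final} shows that in this process a small bias of constant sign produces a firewall. Section~\ref{sec:bias} shows that the bias becomes Gaussian while it is still small.

\begin{definition}
Let $(\nu_t)_{t\ge0}$ be probability measures on $[0,1]$. The \emph{lattice process} on $\Z^d$ starts from independent types and slacks as above. Each site has a Poisson clock of rate $\eps$, and a ring at time $t$ carries an independent mark with law $\nu_t$. If the occupant is unhappy when the clock rings, the site \emph{flips}: it receives a newcomer of the opposite type whose slack is the mark.
\end{definition}

We write $\sigma_t$, $\theta_t$ and $b_t$ for the types, slacks and bias in this process. The next proposition is proved in Appendix~\ref{app:lattice}.

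\begin{prop}\label{prop:lattice}
For each $w$ there is a deterministic family $(\nu_t)$ with the following properties.
\begin{enumerate}
\item[(a)] For every $t$, the slack $\theta_t(0)$ has distribution function $F$.
\item[(b)] Fix $t$ and a finite set of sites. The types and slacks on this set in the torus process, at a suitable random step, converge in total variation as $n\to\infty$ to those of the lattice process at time $t$.
\end{enumerate}
\end{prop}

We use this family from now on, and we assume $\eps\le1/2$. Set
\[
L=\log W,\qquad a_t=e^{\lambda t}/\sqrt W,\qquad \br t=1+t,
\]
and define times $T<T'$ by
\[
a_T=L^{-10},\qquad a_{T'}=L^{d/4-1/8}.
\]
Then $T\le L$, $T'-T=O(\log L)$ and $\ell^2\sim2Tw^2/3$. We partition $\Z^d$ into cubes of side $\lceil\omega w\rceil$, called \emph{cells}, where $\omega=w^{-1/10}$.

Constants $c,C$ are absolute, and $C_p$ depends only on $p$. Every estimate holds for $w$ sufficiently large in terms of $F$ and $p$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(W^{-k})$ for every $k$. We may intersect polynomially many such events.

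\subsection{Determining the final pattern}\label{sec:final}

\paragraph{The Shape of a Firewall}
On the curved edge of a ball, fewer than half of one's neighbors lie inside the ball. We make up the deficit with a thin shell of individuals who do not need half. Define $s_0$ by $F(s_0)=1/4$, and call an individual \emph{tolerant} if his or her slack is at least $s_0$.

\begin{lem}\label{lem:firewall}
There are $0<\eta<(1-s_1)/2$ and $r_0$, depending only on $F$, with the following property. Suppose that within distance $2r_0w$ of $x$, every neighborhood contains at most $\eta W$ minuses, and tolerant pluses occupy at least a quarter of every cell. Then some firewall within that distance contains all pluses of $N(x)$.
\end{lem}
\begin{proof}
Let $U$ consist of all pluses in the Euclidean ball of radius $r_0w$ about $x$, and all tolerant pluses in the ball of radius $(r_0+h)w$. Take $y\in U$ with $|y-x|_2=(r_0-s)w$. If $s\ge2$, then $U$ fills at least a fraction $1-\eta>1/2$ of $N(y)$.

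Otherwise let $v(s)$ be the fraction of $[-1,1]^d$ in the half-space $\{z:z\cdot e\le s\}$, where $e$ is the direction of $y-x$. Then $v(0)=1/2$, and $c\le v'\le C$ on $[-1/2,1/2]$. Up to an error $O(1/r_0)+o(1)$, the fraction of $N(y)$ in $U$ is at least
\[
v(s)-\eta+\tfrac14\bigl(v(s+h)-v(s)\bigr).
\]
For $s\ge0$ this is at least $1/2+ch-\eta$, and the occupant needs at most $1/2$. For $-h\le s<0$ it is at least $1/2-Ch-\eta$, and the occupant needs at most $(1-s_0)/2$. Choose $h$ small compared with $s_0$, and then $\eta$ and $1/r_0$ small compared with $h$.
\end{proof}

\paragraph{From Incubator to Firewall}
We next give a condition on the bias that leads to the situation of Lemma~\ref{lem:firewall}.

\begin{definition}
A site $x$ is a \emph{plus incubator} if, on the cube of radius $wL^{2/5}$ about $x$, the bias is positive throughout $[T,T']$ and at least $L^{-1/4}$ at time $T'$. Minus incubators are defined symmetrically.
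\end{definition}

\begin{prop}\label{prop:incubator}
W.o.p., if $x$ is an incubator, then at time $T'+L^2$ it belongs to a firewall of the same sign lying within distance $2r_0w$ of $x$.
\end{prop}
\begin{proof}
Let $x$ be a plus incubator. Each count below is binomial and is within $W^{2/3}$ of its mean w.o.p. We impose these events in advance, without conditioning on the incubator.

Divide $[T',T'+L^{1/8}]$ into slots of length $L^{-1/4}/5$. In each slot at most $\frac25L^{-1/4}W$ clocks ring in any neighborhood, so no bias changes by as much as $L^{-1/4}$. If $b\ge L^{-1/4}$ on a cube when a slot begins, all flips in the cube during that slot are therefore from minus to plus. Hence $b$ does not decrease on the cube whose radius is smaller by $w$. There are $O(L^{3/8})=o(L^{2/5})$ slots. So on the cube of radius $wL^{2/5}/2$, the bias is positive during $[T,T'+L^{1/8}]$ and nondecreasing during $[T',T'+L^{1/8}]$.

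Call a site \emph{exceptional} if it flipped before time $T$. By Lemma~\ref{lem:apriori}(c), at most a fraction $CL^{-9}$ of each cell is exceptional. At the other sites of the cube, original pluses stay and original minuses are replaced at most once, up to time $T'+L^{1/8}$.

Define $u_0$ by $e^{-\eps u_0}=\eta$, and put
\[
m_0=L^{-1/4},\qquad m_{k+1}=(1-2\eta)\min\{1,m_k/s_1\}.
\]
Suppose $b\ge m_k$ on a cube at time $T'+ku_0$. Every original minus still there with slack below $m_k$ leaves at the next ring. After a further time $u_0$, the bias on the cube smaller by $w$ is thus at least $(1-\eta)F(m_k)-CL^{-9}$. This is at least $m_{k+1}$ by~\eqref{eq:F}. Since $1-2\eta>s_1$, we reach $m_k=1-2\eta$ in $O(\log L)$ rounds.

At that time the original tolerant pluses still fill a fraction $3/8-o(1)$ of each cell, so Lemma~\ref{lem:firewall} applies. From then on $b(x)\ge1-2\eta>s_1$, so a minus at $x$ is unhappy. W.o.p.\ the clock at $x$ rings again before time $T'+L^2$. After that $x$ holds a plus and can be added to the firewall.
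\end{proof}

Theorem~\ref{thm:bias} below locates the incubators. Together with Proposition~\ref{prop:incubator} it gives our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $\gamma_0$ such that the following holds for $d\le3$ and every admissible $F$ of slope $\gamma\ge\gamma_0$. Let $\delta>0$, $w\ge w_0(F,\delta)$ and $n\ge n_0(F,\delta,w)$. The swap process on $(\Z/n\Z)^d$ can be coupled with the Bargmann--Fock field so that, with probability at least $1-\delta$,
\[
\sigma_\infty(x)=\sgn G(x/\ell)\qquad\text{for every site $x$ with $|x|\le\ell/\delta$ and $|G(x/\ell)|\ge\delta$.}
\]
\end{theorem}
\begin{proof}
It suffices to show that every sequence $w\to\infty$ has a subsequence along which the assertion eventually holds. Take the subsequence and the coupling of Theorem~\ref{thm:bias}. We have $wL^{2/5}=o(\ell)$ and $a_{T'}T^{-d/4}\ge L^{-1/8}$, and $G$ is uniformly continuous on compact sets. So with probability tending to one, every site $x$ in the statement is an incubator with the sign of $G(x/\ell)$. By Proposition~\ref{prop:incubator}, at time $T'+L^2$ each belongs to a firewall of that sign inside the cube of radius $2\ell/\delta$. Proposition~\ref{prop:lattice}(b) transfers the state of this cube to the torus. Members of firewalls never move again.
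\end{proof}

\begin{cor}
Under the hypotheses of Theorem~\ref{thm:main}, let $n\to\infty$ and then $w\to\infty$. Let $\mathcal C$ be the nearest-neighbor monochromatic component of the origin in $\sigma_\infty$.
\begin{enumerate}
\item[(a)] The Euclidean distance from the origin to the nearest individual of the other type, divided by $\ell$, converges in law to the distance from $0$ to $\{G=0\}$. In particular, the expected fraction of individuals with a neighbor of the other type tends to zero.
\item[(b)] For $d=1,2$, the ratio $|\mathcal C|/\ell^d$ converges in law to the volume of the component of $0$ in $\{G\ne0\}$, which is almost surely finite.
\item[(c)] For $d=3$ and every $r$, the diameter of $\mathcal C$ exceeds $r\ell$ with probability at least $c-o(1)$.
\end{enumerate}
\end{cor}
\begin{proof}
Almost surely $G(0)\ne0$, the field has zeros, and $\nabla G\neq0$ at all of them (Bulinskaya's lemma, see~\cite{AW}). So $G$ changes sign at every zero, which gives (a).

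The components of $\{G\ne0\}$ are almost surely bounded for $d=1$, by ergodicity, and for $d=2$~\cite{Al,RV}. The component of $0$ is then exhausted by connected compact subsets, and is enclosed by arbitrarily close compact bands on which $G$ has the other sign. Applying Theorem~\ref{thm:main} on these sets gives (b). For $d=3$ the set $\{G>0\}$ almost surely has an unbounded component~\cite{DRRV}. Such a component contains $0$ with positive probability, which gives (c).
\end{proof}

\subsection{Tracking the bias}\label{sec:bias}

Here we explain why the bias becomes Gaussian, and prove the inequality on which the argument rests. The remaining steps are in Appendix~\ref{app:main}.

Where the bias is small, positive and has always been increasing, a fraction of about $\gamma b/2$ of the sites began with a minus who finds it unacceptable. Those who have not yet left do so at rate $\eps$. This suggests $\partial_tb=Kb-\eps(b-b_0)$. So $f\approx b_t/a_t$ should satisfy
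\[
\partial_tf=\Delta f+\rho,\qquad \Delta=K-1,
\]
with a small error $\rho$. The main part of $\rho$ comes from sites where the bias has fallen back since they flipped. For a continuous function $h$, we measure this by the \emph{drop}
\[
D_h(s,t)=\Bigl(h_s^+-\min_{[s,t]}h^+\Bigr)+\Bigl(h_s^--\min_{[s,t]}h^-\Bigr)\le|h_s| .
\]
An exponential times a slowly varying function can drop only near a zero of that function. The next lemma makes this quantitative, with no assumption on the zeros.

\begin{lem}\label{lem:hyst}
Let $f$ and $v$ be absolutely continuous on a compact interval $J$, with $f'=v+\rho$. Let $h_t=e^{\lambda t}f_t$, where $1/2\le\lambda\le1$. Then
\[
\iint_{s\le t,\ s,t\in J}e^{-\lambda t}D_h(s,t)\,ds\,dt\le C\Bigl(\sup_J|v|+\int_J|v'|+\int_J|\rho|\Bigr).
\]
\end{lem}
\begin{proof}
Write $t=s+u$ and $E=\int_s^t(|\rho|+u|v'|)$. If $f_s\ge(2+u)|v_s|$, then for $0\le r\le u$,
\[
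e^{\lambda r}f_{s+r}^+\ge(1+\lambda r)(f_s-r|v_s|-E)\ge f_s-(1+u)E,
\]
because $\lambda f_s\ge(1+\lambda r)|v_s|$. The case $f_s\le-(2+u)|v_s|$ is symmetric. In the remaining case we use $D_h(s,t)\le|h_s|$. With $k=2+u$, this gives
\begin{equation}\label{eq:drop}
e^{-\lambda s}D_h(s,s+u)\le kE+k|v_s|\,\mathbf 1\{|f_s|<k|v_s|\}.
\end{equation}

Let $\psi=\sgn(v)\max\{-k|v|,\min\{f,k|v|\}\}$. This is a Lipschitz function of $(f,v)$, so it is absolutely continuous, and $|\psi|\le k|v|$. On the set $\{|f|<k|v|\}$ we have $\psi'\ge|v|-|\rho|$ almost everywhere. Off this set $\psi=\pm kv$, so $|\psi'|=k|v'|$ almost everywhere. Integrating $\psi'$ gives
\[
\int_J|v|\,\mathbf 1\{|f|<k|v|\}\le2k\sup_J|v|+k\int_J|v'|+\int_J|\rho| .
\]
Also $\int E\,ds\le u\int_J(|\rho|+u|v'|)$. Now integrate~\eqref{eq:drop} over $s$, and then against $e^{-\lambda u}du$.
\end{proof}

We will take $v=\Delta f$, so that $v'=\Delta^2f+\Delta\rho$. The operator $\Delta^2e^{t\Delta}$ has norm $O(\br t^{-2})$, which is integrable. So the error is bounded by $C\eps$ times itself plus a decaying term, and for small $\eps$ it decays. This leads to the following result.

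\begin{theorem}\label{thm:bias}
There is an absolute constant $\gamma_0$ such that the following holds for $d\le3$ and every admissible $F$ of slope $\gamma\ge\gamma_0$. Every sequence $w\to\infty$ has a subsequence, a constant $\alpha>0$, and couplings of the lattice process with $G$, such that for every $r$,
\[
\sup_{|x|\le r\ell}\ \sup_{T\le t\le T'}\Bigl|T^{d/4}\frac{b_t(x)}{a_t}-\alpha G(x/\ell)\Bigr|\longrightarrow0\quad\text{in probability.}
\]
\end{theorem}

\section{Open Questions}

The mixed state is linearly unstable whenever $\gamma>1$, and we expect Theorem~\ref{thm:main} to hold in that whole range. It would then cover uniform tolerances on $[\tau_0,1/2]$ for every $0<\tau_0<1/2$. Our proof uses $1/\gamma$ as a small parameter, and we have not estimated $\gamma_0$. The restriction $d\le3$ comes from the iteration in Proposition~\ref{prop:decay}, and we see no reason for the result to fail in higher dimensions.

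When all tolerances equal $1/2$, there is no linear stage and there are no tolerant individuals to form a shell. Finding a scaling limit for the final state of that process in the plane remains open. It would also be interesting to allow unequal populations, tolerances above $1/2$, or the vacant sites of Schelling's own checkerboard.

\appendix
\section{Deferred Proofs}

\subsection{Proof of Proposition~\ref{prop:lattice}}\label{app:lattice}

Run the torus process in continuous time $s$, proposing each pair of sites at rate $1/(n^d-1)$. To find the state of a finite set at time $s$, explore backwards in time. Whenever a proposal involves an explored site, add the neighborhoods of that site and of its partner. The size of the explored set is dominated by a branching process that does not depend on $n$, and partners are uniform. So with probability tending to one, the pieces grown from the starting set and from the different partners neither meet nor wrap around the torus.

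The exploration therefore converges in total variation to one in which every partner is the origin of a fresh copy of $\Z^d$. In this limit each site receives proposals at rate one. The partners are independent, and a partner at time $s$ has the type, slack and happiness of the origin in an independent copy at time $s$.

Let $q(s)$ be the probability that the origin holds an unhappy plus, and let $\nu^{(s)}$ be the law of its slack given this event. By symmetry both are the same for minuses. So in the limit every unhappy individual is replaced at rate $q(s)$ by one of the opposite type, with slack drawn from $\nu^{(s)}$.

An initially unhappy plus remains so as long as nobody in its neighborhood is replaced. Hence $q(s)\ge q(0)\exp(-W\int_0^sq)$. Since $q(0)>0$, this forces $\int_0^\infty q=\infty$. The change of time $t=\eps^{-1}\int_0^sq$ now gives (b). Swaps conserve the slacks, and the torus process is translation invariant. So the slack at the origin has law $F$ at all times, which gives (a). \qed

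\subsection{Proof of Theorem~\ref{thm:bias}}\label{app:main}

For a stationary random field, $\|\cdot\|_p$ denotes the $L^p$ norm of its value at one site, and $p\ge2$ throughout. Let $\F_R$ be generated by the initial data, clocks and marks within distance $Rw$ of the origin. For a field $g$, we write $\E_Rg$ for the stationary field whose value at the origin is $\E[g(0)\mid\F_R]$.

\paragraph{The heat kernel}
Let $P_t=e^{t\Delta}=\sum_ke^{-t}\frac{t^k}{k!}K^k$. Denote its kernel by $p_t$, and let $\nabla_zg=g(\cdot+z)-g$.

\begin{lem}\label{lem:heat}
\begin{enumerate}
\item[(a)] $\sum_y|\nabla_zp_t(y)|\le C|z|w^{-1}\br t^{-1/2}+2e^{-t}$.
\item[(b)] $\sum_y|\Delta^jp_t(y)|\le C\br t^{-j}$ for $j=1,2$, and $\sum_y\sup_{u\ge t}|\Delta p_u(y)|\le C\br t^{-1}$.
\item[(c)] If $\xi=\E_R\xi$ is centered and $R\ge1$, then $\|P_t\xi\|_p\le C_pR^{d/2}\br t^{-d/4}\|\xi\|_p$.
\end{enumerate}
\end{lem}
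\begin{proof}
For $k\ge1$, the kernel of $K^k$ is a product of symmetric unimodal laws on $\Z$. By Fourier inversion, their atoms are at most $C/(w\sqrt k)$. Shifting such a law by one changes it in $\ell^1$ by twice its largest atom. Averaging over $k$ gives (a). It also shows that $p_t$ gives mass at most $CR^d\br t^{-d/2}$ to any cube of side $\lceil Rw\rceil$.

The operator $\Delta$ is the average of $-\frac12\nabla_z\nabla_{-z}$ over $|z|\le w$. Split $P_t$ into $2j$ equal factors and apply (a) to each. This gives the first part of (b). The second follows from $\Delta p_u=-\int_u^\infty\Delta^2p_s\,ds$.

For (c), group the sum $P_t\xi(0)$ by cubes of side $\lceil Rw\rceil$. The cubes fall into $4^d$ classes, within each of which the terms are independent. By the Marcinkiewicz--Zygmund inequality, the norm is at most $C_p\|\xi\|_p$ times the square root of the sum of the squared masses of the cubes.
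\end{proof}

\paragraph{Removing the lattice noise}
Let $N_t$ be a counting process with continuous compensator $\mu_t$. Then $\exp(\pm\omega(N_t-\mu_t)-\omega^2\mu_t)$ is a supermartingale, so w.o.p.\ $|N_t-\mu_t|\le\omega\mu_t+L^2/\omega$ for all $t$. The same bound holds for a binomial variable with mean $\mu$. Every cell $Q$ has $a_0|Q|\ge cw^{2/5}$, so w.o.p.
\begin{equation}\label{eq:conc}
|N-\mu|\le\omega\mu+\omega^2a_0|Q| .
\end{equation}
When a count involves a random interval of slacks, we apply~\eqref{eq:conc} to all intervals with endpoints in $W^{-2}\Z$ and round. Rounding changes the $F$-measure by at most $2\gamma W^{-2}$, which the error terms absorb.

We write $\err_t$ for any quantity bounded by $w^{-1/20}L^Ca_t$. Thus $|\err_t|\le\zeta a_t$, where $\zeta=w^{-1/25}$. Statements made w.o.p.\ hold for all $t\le T'$ and all sites within distance $W^2$ of the origin. The variables whose moments we take are bounded by a power of $W$, so the exceptional events do not affect the estimates.

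Let $S_t(y)$ be the type that $y$ would have if its clock rang at time $t$. Define
\[
B_t=\sup_{s\le t}|b_s|,\qquad M_t=b_t-b_0-\eps\int_0^t(KS_s-b_s)\,ds .
\]
At each site, $WM_t/2$ is the difference of two compensated counts of flips.

\begin{lem}\label{lem:apriori}
The following hold w.o.p.
\begin{enumerate}
\item[(a)] $B_t\le CLa_t$ and $M_t=\err_t$.
\item[(b)] If $|x-y|\le r$ and $\omega w\le r\le w$, then $|b_t(x)-b_t(y)|\le CL\sqrt{r/w}\,a_t$. In particular $b_t$ varies by $\err_t$ across a cell.
\item[(c)] For $y\in Q$, flips occur in $Q$ at rate at most $(2B_t(y)+\err_t)|Q|$. Their number up to time $t$ is at most $(2\int_0^tB_s(y)ds+\err_t)|Q|\le CLa_t|Q|$.
\item[(d)] $B_t\le|b_0|+\int_0^te^{-\eps(t-s)}KB_s\,ds+\err_t$.
\end{enumerate}
Moreover $\|B_t\|_p\le C_pa_t$ for $t\le T'$.
\end{lem}
\begin{proof}
A site $y$ with $\theta_0(y)\ge B_t(y)$ still has its original occupant, who is happy, so $S_t(y)=\sigma_0(y)$. Apply~\eqref{eq:conc} to the original slacks of each type in $Q$, and use $\eps F(s)\le s$. Note that $S_t-\sigma_0$ has opposite signs on the two original types. We find that both the flip rate in $Q$ and $\eps|\sum_Q(S_t-\sigma_0)|$ are at most
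\begin{equation}\label{eq:rate}
\bigl((1+\omega)\max_QB_t+\omega a_0\bigr)|Q| .
\end{equation}
The definition of $M$ gives
\[
b_t=b_0+M_t+\int_0^t\eps e^{-\eps(t-s)}\bigl(K(S_s-\sigma_0)-M_s\bigr)ds .
\]
Let $\bar B_t(x)=W^{-1}\sum|Q|\max_QB_t$, summed over the cells meeting $N(x)$. These cells have total volume at most $(1+C\omega)W$. By~\eqref{eq:conc} and~\eqref{eq:rate}, $|M_t|\le C\omega L(\bar B_t+a_0)$, and so
\begin{equation}\label{eq:Bbar}
B_t\le|b_0|+\int_0^te^{-\eps(t-s)}\bar B_s\,ds+C\omega L(\bar B_t+a_0).
\end{equation}
Here we could put $B_t$ in place of $|b_t|$ because the right side is nondecreasing in $t$.

By Hoeffding's inequality, w.o.p.\ $|b_0|\le La_0$ and (b) holds at time zero. Set $Y_t=\sup_xe^{-|x|/(wL)}B_t(x)$. Sites with $|x|>wL^3$ contribute at most $a_0$, since $B_t\le1$. So~\eqref{eq:Bbar} gives
\[
Y_t\le3La_0+(1+C/L)\int_0^te^{-\eps(t-s)}Y_s\,ds .
\]
Gronwall's inequality yields $Y_t\le CLa_t$. By translation invariance this proves (a).

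By~\eqref{eq:conc} and~\eqref{eq:rate}, each cell now has at most $CLa_t|Q|$ flips. The symmetric difference of $N(x)$ and $N(y)$ is covered by cells of total volume $CWr/w$, which proves (b). We may therefore replace $\max_QB_t$ by $B_t(y)+\err_t$. This turns~\eqref{eq:rate} into (c) and~\eqref{eq:Bbar} into (d). Finally, take norms in (d), use $\|b_0\|_p\le C_pa_0$, and apply Gronwall's inequality again.
\end{proof}

We now define
\[
f_t=(b_t-M_t)/a_t,\qquad \rho_t=\partial_tf_t-\Delta f_t .
\]
The field $f$ is stationary in space and absolutely continuous in time. It is centered, by the symmetry between the types. We also put $H_t(y)=a_t^{-1}\int_0^tD_h(s,t)\,ds$, where $h_u=a_uf_u(y)$.

\begin{lem}\label{lem:equation}
W.o.p., $|\rho_t|\le\eps e^{-\lambda t}|f_0|+C\eps KH_t+AK(b_t^2)/a_t+\zeta$.
\end{lem}
\begin{proof}
Let $S^0_t(y)=\sgn b_t(y)$ if $\theta_0(y)<|b_t(y)|$, and $S_t^0(y)=\sigma_0(y)$ otherwise. Applying~\eqref{eq:conc} and Lemma~\ref{lem:apriori}(b) in each cell gives
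\[
\eps KS_t^0=\eps b_0+K\bigl(\eps F(|b_t|)\sgn b_t\bigr)+\err_t .
\]
We have $\partial_tf_t=\eps(KS_t-b_t)/a_t-\lambda f_t$. In view of~\eqref{eq:F}, it is enough to show that for every $y\in Q$, at most $(2a_tH_t(y)+\err_t)|Q|$ sites of $Q$ have $S_t\ne S^0_t$.

Such a site $z$ must have flipped. Say it first did so at time $s$, from minus to plus, so that $\theta_0(z)<b_{s-}(z)$. If $b(z)>\theta_0(z)$ throughout $[s,t]$, the newcomer has stayed happy, and $S_t(z)=S^0_t(z)=1$. Therefore $\theta_0(z)$ lies between $\inf_{[s,t]}b(z)^+$ and $b_{s-}(z)$.

Cut time into slots of length $\omega$. We have $b_u(z)=h_u+\err_t$ for $u\le t$, and $|h'_u|\le CLa_t$ by Lemma~\ref{lem:apriori}(c). So for all the sites whose first flip falls in a given slot, $\theta_0(z)$ lies in one of two intervals, one for each type. Their total length is $D_h(s,t)+\err_t$, for any $s\le t$ in the slot. For a fixed interval $I$, the number of sites of $Q$ with $\theta_0\in I$ whose clock rings in the slot is binomial, with mean at most $\gamma|I|\cdot\eps\omega|Q|=\omega|I||Q|$. Apply~\eqref{eq:conc} and sum over the $O(L/\omega)$ slots.
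\end{proof}

\paragraph{Bounding the hysteresis}
Let $t_j=2^j-1$ for $j\ge0$, and $t_j=0$ for $j<0$. Given a horizon $t^*$, let $J_j=[t_j,t_{j+1}]\cap[0,t^*]$. We consider only indices with $t_j\le t^*$.

\begin{lem}\label{lem:absorb}
Let $\eps$ be below a suitable absolute constant, and let $t^*\le T'$, $0\le\kappa\le d/4$ and $\Gamma\ge1$. Suppose $\|f_t\|_p\le\Gamma\br t^{-\kappa}$ for $t\le t^*$. Put $q=A\int_0^{t^*}\|b_t\|_{2p}^2\,a_t^{-1}dt+2\zeta T'$. Then
\[
z_j:=\Bigl\|\int_{J_j}|\rho|\Bigr\|_p\le C\bigl(\eps\Gamma2^{-j(1+\kappa)}+q\bigr),\qquad
\Bigl\|\sup_{J_j}|\Delta f|\Bigr\|_p\le C\bigl(\Gamma2^{-j(1+\kappa)}+q\bigr).
\]
If $t^*\le T$, the terms $q$ can be omitted, and $\|\sup_{t\in J_j}B_t/a_t\|_p\le C\Gamma2^{-j\kappa}$.
\end{lem}
\begin{proof}
Let $J=J_{j-1}\cup J_j$ and $v=\Delta f$, so that $v'=\Delta^2f+\Delta\rho$. For $t\in J$ we have $\br{t-t_{j-2}}\ge c2^j$ and
\[
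f_t=P_{t-t_{j-2}}f_{t_{j-2}}+\int_{t_{j-2}}^tP_{t-s}\rho_s\,ds .
\]
The integral contributes to $\sup_J|v(0)|+\int_J|\Delta^2f(0)|$ at most
\[
\sum_y\Bigl(\sup_{u\ge0}|\Delta p_u(y)|+\int_0^\infty|\Delta^2p_u(y)|\,du\Bigr)\int_{J_{j-2}\cup J}|\rho_s(y)|\,ds .
\]
So Lemma~\ref{lem:heat}(b) and Minkowski's inequality give
\begin{equation}\label{eq:v}
\Bigl\|\sup_J|v|+\int_J|v'|\Bigr\|_p\le C\bigl(\Gamma2^{-j(1+\kappa)}+z_{j-2}+z_{j-1}+z_j\bigr).
\end{equation}
In $\int_{J_j}H_t\,dt$, Lemma~\ref{lem:hyst} bounds the norm of the part with $s\ge t_{j-1}$ by the right side of~\eqref{eq:v}. The part with $s<t_{j-1}$ has norm at most $C\Gamma\exp(-2^{j-2})$, since $D_h(s,t)\le|h_s|$. Lemma~\ref{lem:equation} now gives
\[
z_j\le u_j+C_1\eps(z_{j-2}+z_{j-1}+z_j),\qquad u_j:=C_1\eps\Gamma2^{-j(1+\kappa)}+q,
\]
with $C_1$ absolute. Since $u_{j-1}\le4u_j$, the finite number $m=\max_jz_j/u_j$ satisfies $m\le1+21C_1\eps m$. So $m\le2$ for small $\eps$. This proves the first bound, and~\eqref{eq:v} gives the second.

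If $t^*\le T$, then $q\le C_pAL^{-10}+2\zeta T'\le\eps4^{-j}$. Integrating $\partial_tf=\Delta f+\rho$ then gives $\|\sup_{J_j}|f|\|_p\le C\Gamma2^{-j\kappa}$. The last claim follows because, w.o.p.,
\[
\sup_{t\in J_j}B_t/a_t\le\zeta+\sum_{i\le j}e^{-\lambda(t_j-t_{i+1})^+}\sup_{J_i}|f| .\qedhere
\]
\end{proof}

\paragraph{The slacks of the newcomers}
Lemma~\ref{lem:heat}(c) gives $\|P_tf_0\|_p\le C_p\br t^{-d/4}$. In the other direction, $P_tf_0(0)$ is a sum of independent signs with weights $\sqrt W\,Kp_t(y)$, and half the mass of $Kp_t$ lies on $CW\br t^{d/2}$ sites. By the Cauchy--Schwarz and Khintchine inequalities, $\E(P_tf_0)^+\ge2c_0\br t^{-d/4}$ for an absolute $c_0>0$. We will prove by induction on $t^*\le T$ that
\begin{equation}\label{eq:H}
\|f_t-P_tf_0\|_2\le c_0\br t^{-d/4}\qquad\text{for all }t\le t^* .
\end{equation}
Its first use is to show that newcomers cannot have their slacks concentrated in a short interval.

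\begin{lem}\label{lem:newcomers}
Suppose $\eps$ is below a suitable absolute constant and~\eqref{eq:H} holds. Then for every $j$ and every interval $I$,
\[
\int_{J_j}a_u\nu_u(I)\,du\le C2^{jd/4}(\gamma|I|+\zeta a_0).
\]
\end{lem}
\begin{proof}
It suffices to bound the integral over $[t,t']\subset J_j$ with $t'-t\le c_12^j$, where $c_1$ is a small absolute constant. Let $Q$ be the cell of the origin, and put
\[
X=\inf_{t\le u\le t'}\Bigl(\frac{f_u(0)}3-\frac{2\eps}{a_u}\int_0^uB_s(0)\,ds\Bigr)-3\zeta .
\]
By~\eqref{eq:H}, $\E f_t^+\ge c_0\br t^{-d/4}$, and Lemma~\ref{lem:absorb} applies with $p=2$, $\kappa=d/4$ and an absolute $\Gamma$. Hence
\[
\E X^+\ge(c-Cc_1-C\eps)2^{-jd/4}-3\zeta\ge\tfrac c2\,2^{-jd/4}
\]
for small $c_1$ and $\eps$.

W.o.p.\ the following holds when $X>0$. The bias is positive on $Q$ throughout $[t,t']$, so everyone who arrives in $Q$ during this period is still there at time $t'$. Every remaining original minus with slack below $\min_Qb_u$ is unhappy. Count these using~\eqref{eq:conc} and~\eqref{eq:F}, subtracting the flips bounded in Lemma~\ref{lem:apriori}(c). This shows that the flip rate in $Q$ is at least $a_uX|Q|$.

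Now apply~\eqref{eq:conc} to the flips during $[t,t']$ with marks in $I$. W.o.p., the fraction of $Q$ with $\theta_{t'}\in I$ is at least
\[
\tfrac12X^+\int_t^{t'}a_u\nu_u(I)\,du-\omega^2a_0 .
\]
By Proposition~\ref{prop:lattice}(a), the expectation of this fraction is at most $\gamma|I|$.
\end{proof}

\paragraph{Bounding the range of dependence}

\begin{lem}\label{lem:local}
Suppose~\eqref{eq:H} holds, and that $\|f_t\|_p\le C_p\br t^{-\kappa}$ for all $p$ and all $t\le t^*$, where $0\le\kappa\le d/4$. Fix $\beta>1+d/4-\kappa$. If $t_k\le t^*$ and $2^{k\beta}\le R\le\sqrt L$, then
\[
\|f_{t_k}-\E_Rf_{t_k}\|_p\le C_pR^{-10}.
\]
The constants may depend on $\beta$ and $\kappa$, of which we will use only finitely many values.
\end{lem}
\begin{proof}
Write $t=t_k$. We may assume $R\ge4$. Resample all randomness at distance greater than $Rw$ from the origin, and let $\tilde b,\tilde B$ refer to the new process. Since $\zeta\le e^{-R}$, it suffices by Jensen's inequality to show $\|b_t(0)-\tilde b_t(0)\|_p\le C_pR^{-10}a_t$. Put
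\[
Z(y)=1+\sum_{0\le j<k}2^{jd/4}\sup_{u\in J_j}\frac{B_u(y)+\tilde B_u(y)}{a_u},\qquad
Z^*=\max_{|x|\le Rw}\frac1W\sum_{|y-x|\le2w}Z(y).
\]
Lemma~\ref{lem:absorb} gives $\|Z(y)\|_p\le C_p(k+1)2^{k(d/4-\kappa)}$.

Combine~\eqref{eq:conc} with Lemmas~\ref{lem:apriori}(c) and~\ref{lem:newcomers}. W.o.p., for all $y\in Q$ and all intervals $I$, the number of individuals with slack in $I$ who live in $Q$ at some time up to $t$ is at most
\begin{equation}\label{eq:density}
CZ(y)(\gamma|I|+\zeta a_0)|Q| .
\end{equation}

A site within distance $Rw$ becomes \emph{spoiled} when it first flips in exactly one of the two processes. Until then it has the same occupant in both. It can be spoiled only while that occupant's slack lies between $-\sigma b$ and $-\sigma\tilde b$. By Lemma~\ref{lem:apriori}(b) and~\eqref{eq:density}, averaged over $y\in Q$, sites of $Q$ are spoiled at rate at most
\[
C\sum_{y\in Q}Z(y)\bigl(|b_u(y)-\tilde b_u(y)|+\zeta a_u\bigr).
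\]
For $|x|\le(R-3)w$, bound $|b_u(x)-\tilde b_u(x)|$ by twice the spoiled fraction of $N(x)$, and use~\eqref{eq:conc}. For $(R-3)w<|x|\le(R-1)w$, the initial biases agree, and counting all flips by Lemma~\ref{lem:apriori}(c) gives the bound $CZ^*a_t$. Hence
\[
Y_u=\max_{|x|\le(R-1)w}e^{-|x|/w}|b_u(x)-\tilde b_u(x)|
\]
satisfies, w.o.p.\ and for $u\le t$,
\[
Y_u\le C_2Z^*\br t a_te^{-R}+C_2Z^*\int_0^uY_s\,ds .
\]
If $C_2Z^*\br t\le R/2$, Gronwall's inequality gives $Y_t\le Re^{-R/2}a_t$.

The variable $Z^*$ is at most a constant times the maximum of $CR^d$ averages of $Z$. By the choice of $\beta$, each average has $L^{p'}$ norm at most $C_{p'}R^{1-c}/\br t$, for every $p'$. Markov's inequality with large $p'$ shows that $C_2Z^*\br t>R/2$ has probability at most $C_pR^{-20p}$. On that event use the Cauchy--Schwarz inequality and $\|b_t\|_{2p}\le C_pa_t$.
\end{proof}

\paragraph{Reaching the central limit exponent}

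\begin{prop}\label{prop:decay}
If $\eps$ is below a suitable absolute constant, then~\eqref{eq:H} holds with $t^*=T$. Moreover, for $k\ge0$ and $t_k\le t\le T$,
\begin{equation}\label{eq:decay}
\|f_t\|_p\le C_p\br t^{-d/4},\qquad \|f_t-P_{t-t_k}f_{t_k}\|_p\le C_p\sqrt\eps\,2^{-ck}\br t^{-d/4}.
\end{equation}
\end{prop}
\begin{proof}
Inequality~\eqref{eq:H} is trivial up to time $t_0=0$. Assume it holds up to $t_j$. We prove~\eqref{eq:decay} up to $t^*=\min\{t_{j+1},T\}$, with constants that do not depend on $j$ or $\eps$. For small $\eps$, the case $p=2$, $k=0$ then extends~\eqref{eq:H} to $t^*$ and completes the induction.

Suppose that $\|f_t\|_p\le C_p\br t^{-\kappa}$ for all $p$ and $t\le t^*$. By Lemma~\ref{lem:apriori} this is true for $\kappa=0$. Let $\kappa'=\min\{d/4,\kappa+1/20\}$. Since $d\le3$,
\[
1+\kappa-2(1+d/4-\kappa)\kappa'\ge2\kappa^2-2.4\kappa+0.825>0.1 .
\]
So we can fix $\beta>1+d/4-\kappa$ with $2\beta\kappa'<1+\kappa$.

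For $i<j$, let $g_i=f_{t_{i+1}}-P_{2^i}f_{t_i}=\int_{J_i}P_{t_{i+1}-s}\rho_s\,ds$. This field is centered. Lemma~\ref{lem:absorb} gives $\|g_i\|_p\le C_p\eps2^{-i(1+\kappa)}$.

Put $R_0=2^{(i+1)\beta}$ and let $R_0\le R\le\sqrt L$. The kernel $p_{2^i}$ has mass at most $e^{-cR}$ beyond distance $Rw$. So Lemma~\ref{lem:local}, used with horizon $t_j$, gives
\[
\|g_i-\E_{2R}g_i\|_p\le C_p\min\{\eps,R^{-10}\}\le C_p\sqrt\eps\,R^{-5}.
\]
For $R_0^2\le u\le T$, expand $g_i$ as a telescoping sum of the fields $\E_{2R}g_i$, over $R=R_0,2R_0,4R_0,\dots$ up to $\sqrt u$, plus a remainder. Apply Lemma~\ref{lem:heat}(c) to each term, and bound the remainder by its norm. The result is
\[
\|P_ug_i\|_p\le C_p\sqrt\eps\,2^{-i(1+\kappa)}\min\bigl\{1,(2^{2i\beta}/\br u)^{d/4}\bigr\}
\le C_p\sqrt\eps\,2^{-i(1+\kappa-2\beta\kappa')}\br u^{-\kappa'} .
\]
For $u<R_0^2$ the same bound follows from $\|P_ug_i\|_p\le\|g_i\|_p$.

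Now let $t\in J_m$ and $k\le m\le j$. Then
\[
f_t-P_{t-t_k}f_{t_k}=\sum_{k\le i<m}P_{t-t_{i+1}}g_i+\int_{t_m}^tP_{t-s}\rho_s\,ds .
\]
For $i\le m-2$ we have $t-t_{i+1}\ge\br t/2$, and we use the bound just proved. The other terms have norm at most $C_p\eps2^{-m(1+\kappa)}$. The total is at most $C_p\sqrt\eps\,2^{-ck}\br t^{-\kappa'}$. Taking $k=0$ gives $\|f_t\|_p\le C_p\br t^{-\kappa'}$. After at most fifteen rounds we have $\kappa'=d/4$, which is~\eqref{eq:decay}.
\end{proof}

We choose $\gamma_0$ so that all the smallness conditions on $\eps=1/\gamma$ hold.

\paragraph{The Gaussian limit}
We first find the finite-dimensional limits of $\Phi(x)=T^{d/4}f_T(\lfloor\ell x\rfloor)$. Fix $k$, and put $R=4^k$, $\xi=\E_Rf_{t_k}$ and $u=T-t_k$. Lemma~\ref{lem:local} with $\beta=2$, and the same telescoping argument, give $\|P_u(f_{t_k}-\xi)\|_2\le CR^{-8}T^{-d/4}$. Together with~\eqref{eq:decay}, this shows that $\Phi$ is within $C2^{-ck}$ in $L^2$ of
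\[
\Phi_k(x)=T^{d/4}P_u\xi(\lfloor\ell x\rfloor).
\]

A sum of centered variables with a dependency graph of bounded degree is asymptotically normal if its variance converges and the sum of the third absolute moments tends to zero~\cite{CS}. Group any linear combination of values of $\Phi_k$ by cubes of side $Rw$. The degree is then bounded, and the third moments sum to $O(T^{-d/4})$. The covariance of $\Phi_k(x)$ and $\Phi_k(y)$ is
\[
T^{d/2}\sum_{|z|\le2Rw}\E[\xi(0)\xi(z)]\;p_{2u}\bigl(\lfloor\ell x\rfloor-\lfloor\ell y\rfloor+z\bigr).
\]
Each coordinate of $p_{2u}$ has variance $2uw(w+1)/3\sim\ell^2$. The local central limit theorem for the powers of $K$ holds uniformly in $w$, by Fourier inversion. Powers below $u$ have total weight at most $e^{-cT}$ in $P_{2u}$ and can be discarded. So the covariance equals $\chi e^{-|x-y|_2^2/2}+o(1)$, where $\chi=\chi(w,k)$ is bounded and does not depend on $x$ or $y$.

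Pass to a subsequence along which $\chi(w,k)$ converges for every $k$. The square roots of the limits form a Cauchy sequence, by the $L^2$ approximation. If $\alpha$ is their limit, then $\Phi\to\alpha G$ in finite-dimensional distributions. By~\eqref{eq:H}, $\|\Phi(0)\|_2\ge c$, so $\alpha>0$.

Next we extend the estimates to time $T'$. Lemma~\ref{lem:absorb} and~\eqref{eq:decay} give $\|B_t\|_p\le C_pa_t\br t^{-d/4}$ for $t\le T$. Lemma~\ref{lem:apriori}(d), with Gronwall's inequality started at time $T$, extends this to $t\le T'$. So Lemma~\ref{lem:absorb} applies with $t^*=T'$, $\kappa=d/4$ and $q=O(L^{-d/4-1/8})$. Put $\Psi=T^{d/4}P_{T/2}f_{T/2}$. Since $T'-T=O(\log L)$, we obtain
\begin{equation}\label{eq:late}
\Bigl\|\sup_{T\le t\le T'}|T^{d/4}f_t-\Psi|\Bigr\|_p=O(L^{-1/9})\qquad\text{for every }p .
\end{equation}

Finally, take a grid of mesh $\lceil wL^{-6}\rceil$. For grid points $x,y$, Lemma~\ref{lem:heat}(a) and~\eqref{eq:decay} give $\|\Psi(x)-\Psi(y)\|_p\le C_p|x-y|/\ell$. By Kolmogorov's criterion, the multilinear interpolation of $\Psi$ from the grid, rescaled by $\ell$, is tight for locally uniform convergence. By~\eqref{eq:late} its limit is $\alpha G$. Skorokhod's theorem gives couplings in which it converges in probability.

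The number of grid points within distance $2r\ell$ of the origin is at most a fixed power of $L$. So~\eqref{eq:late} with large $p$ shows that $T^{d/4}f_t-\Psi$ tends to zero in probability, uniformly over these points and over $t\in[T,T']$. By Lemma~\ref{lem:apriori}(a) and (b), the value of $b_t/a_t$ at any site differs from that of $f_t$ at the nearest grid point by at most $CL^{-2}=o(T^{-d/4})$. This proves Theorem~\ref{thm:bias}. \qed

\end{document}
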